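\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\fS{{\mathfrak S}}
\def\rH{{\mathrm H}}
\def\sfl{{\mathsf l}}
\def\sfm{{\mathsf m}}
\def\sfs{{\mathsf s}}
\def\Aut{\mathrm{Aut}}
\def\CH{\mathrm{CH}}
\def\Cr{\mathrm{Cr}}
\def\End{\mathrm{End}}
\def\Gal{\mathrm{Gal}}
\def\IJ{\mathrm{IJ}}
\def\JJ{\mathrm{J}}
\def\Or{\mathrm{Or}}
\def\PGL{\mathrm{PGL}}
\def\Pic{\mathrm{Pic}}
\def\Nm{\mathrm{N}}
\def\Tr{\mathrm{Tr}}
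\def\pr{\mathrm{pr}}

\title[Jacobians and the Zariski problem]{Jacobians and the Zariski problem over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We exhibit a threefold which is stably rational and nonrational over every field, settling Zariski's cancellation problem for function fields in characteristic $2$. We also obtain geometrically rational examples over all finite fields, and stably linearizable, nonlinearizable Cremona transformations of complex $3$-space, of every even order.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Zariski's problem asks whether a variety $X$ over a field $k$ must be rational when $X\times \bA^r$ is rational for some $r$. Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{BCTSS} gave a negative answer, with Ch\^atelet surfaces over fields admitting an $\fS_3$-extension and with threefolds fibered in such surfaces. Shepherd-Barron \cite{SB} showed that $r=2$ suffices for these. Recently, Tschinkel and Zhang \cite{TZ} found stably rational smooth cubic threefolds in characteristic zero.

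The constructions of \cite{BCTSS} exclude characteristic $2$, where the double covers that define the relevant Prym varieties become wildly ramified. Other rationality questions have since been resolved in this characteristic, see \cite{BW}, \cite{Ciurca}, \cite{AA}. To our knowledge, Zariski's problem has remained open over finite and over algebraically closed fields of characteristic $2$, and no \emph{geometrically rational} counterexample was known over any finite field. Stably rational surfaces are rational over algebraically closed fields, by Castelnuovo's criterion, and over finite fields, by \cite{CT}. Thus the first dimension to consider is $3$.

The problem has an equivariant form \cite{Popov}, \cite{Pro}: is a finite subgroup of the complex Cremona group $\Cr_d$ linearizable, if it becomes so in some $\Cr_{d+r}$? The known counterexamples in $\Cr_2$ are nonabelian, see, e.g., \cite{Isk}, \cite{LPR}, \cite{TZ}. There are no cyclic ones. Indeed, no nontrivial element of a stably linearizable finite subgroup of $\Cr_2$ fixes a curve of positive genus \cite[Theorem 1.1]{BP}, and a cyclic group with this property is linearizable \cite[Theorem 1]{Blanc}. Again, we are led to threefolds.

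We prove the following:
\begin{itemize}
\item Theorem~\ref{thm:main}: over \emph{every} field, the threefold $X$ given by
$$
y^2+yz-(t^5+t)z^2=x^3-f(t)(x+1),
$$
with
$$
f(t)=7+t^{50}+t^{100}+(t^5+t)(1+2t^{50})^2,
$$
is not rational, while $X\times \bA^2$ is rational;
\item Theorem~\ref{thm:finite}: over every finite field there is a stably rational, nonrational threefold which becomes rational over the quadratic extension;
\item Theorem~\ref{thm:cremona}: for every even $n$, the group $\Cr_3$ has uncountably many conjugacy classes of elements of order $n$ which are linearizable in $\Cr_5$, but are not even products of linearizable elements of $\Cr_3$.
\end{itemize}

All examples are fibered in Ch\^atelet surfaces. Their stable rationality, in Section~\ref{sect:stable}, is a characteristic-free version of \cite{BCTSS} and \cite{SB}. The main new ingredient is the nonrationality criterion of Theorem~\ref{thm:irr}. It belongs to the Clemens--Griffiths method \cite{CG}, but uses only intersection numbers of three curves on the generic fiber and of their conjugates. In particular, it requires no Prym varieties and no analysis of degenerate fibers, and it is unaffected by wild ramification. The other two theorems rest on the sign in the Torelli theorem, which was used as an obstruction to rationality by Benoist and Wittenberg \cite{BW}, and as an obstruction to linearizability by Kresch, Tanimoto, and Tschinkel \cite[Example 6.3]{KTT}.

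\section{Generalities}
\label{sect:gen}

\subsection*{Notation}
Fields have arbitrary characteristic, unless stated otherwise, and $\bar k$ is an algebraic closure of $k$. Rationality is understood over the ground field. The Jacobian $\JJ(C)$ of a smooth projective curve carries its principal polarization; for disconnected $C$ it is the product of the Jacobians of the components. In the next two subsections the ground field is algebraically closed.

\subsection*{Curves}
A principally polarized abelian variety is the product of a uniquely determined set of indecomposable principally polarized abelian subvarieties, which we call its \emph{factors}. The factors of $\JJ(C)$ are the Jacobians of the components of $C$ of positive genus; see \cite[Section 2.1]{BW}.

We use the Torelli theorem in its precise form \cite[Section 12]{Milne}: for connected curves $C$, $C'$ of genus $\ge 2$, every polarized isomorphism $\JJ(C)\to \JJ(C')$ equals $\pm\phi_*$ for an isomorphism $\phi\colon C\to C'$. Moreover, $\Aut(C)$ acts faithfully on $\JJ(C)$, and some automorphism of $C$ acts as $-1$ if and only if $C$ is hyperelliptic.

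If the function field of $C$ is generated by two functions, of degrees $d_1$ and $d_2$, then $g(C)\le (d_1-1)(d_2-1)$. Hence a curve with a map of degree $3$ to $\bP^1$ is non-hyperelliptic when $g(C)\ge 3$, and this map is unique up to $\PGL_2$ when $g(C)\ge 5$.

\subsection*{Norms of homomorphisms}
A homomorphism $a\colon A\to A'$ of principally polarized abelian varieties has an adjoint $a^\dagger\colon A'\to A$. By positivity of the Rosati involution \cite[Section 21]{Mumford}, $\End(A\times A')\otimes \bR$ is a product of real, complex, and quaternionic matrix algebras, with $\dagger$ as conjugate transpose. We write $\|a\|$ for the operator norm, so that $\|a\|^2$ is the largest root of the characteristic polynomial of $a^\dagger a$. This norm is submultiplicative and invariant under $\dagger$. Polarized automorphisms and projections to factors have norm $1$. The characteristic polynomial of $a^\dagger a$ is monic and integral, with nonnegative roots, so that
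\begin{equation}
\label{eqn:one}
a\ne 0\quad\Rightarrow\quad \|a\|\ge 1.
\end{equation}

Let $Y$ be a connected curve, $j\colon Y\to \JJ(Y)$ an Abel--Jacobi map, $u\colon \JJ(Y)\to A$ a homomorphism, and $\Theta$ a theta divisor on $A$. Poincar\'e's formula for the class of $j(Y)$ and the trace formula give
\begin{equation}
\label{eqn:degree}
\deg\,(uj)^*\Theta=\tfrac12\Tr(u^\dagger u)=\tfrac12\Tr(uu^\dagger)\le \|u\|^2\dim(A).
\end{equation}

\subsection*{Ch\^atelet surfaces}
Let $L/K$ be a separable quadratic extension, with conjugation denoted by a bar, and $P\in K[x]$ a monic separable cubic polynomial. The equation
\begin{equation}
\label{eqn:chatelet}
\Nm_{L/K}(\eta)=P(x)
\end{equation}
defines a surface over $K$. It has a smooth projective model $S$, a conic bundle over $\bP^1$, which over $L$ is given by
$$
uv=x_0^4P(x_1/x_0)\,w^2.
$$
Here $u,v$ take values in $\cO(2)$, $w$ takes values in $\cO$, and conjugation exchanges $u$ and $v$. There are four singular fibers, over the roots of $P$ and over $\infty$. Fix a root $\theta$ of $P$ and consider the curves
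$$
\sfl=\{x=\theta,\ u=0\},\quad \sfm=\{x=\infty,\ u=0\},\quad \sfs=\{u=w=0\}.
$$
The first is defined over $L(\theta)$, and the other two over $L$. Replacing $u$ by $v$ gives $\bar\sfl$, $\bar\sfm$, $\bar\sfs$. We have
\begin{equation}
\label{eqn:numbers}
\begin{gathered}
\sfl^2=\sfm^2=-1,\qquad \sfl\cdot\bar\sfl=\sfm\cdot\bar\sfm=1,\qquad \sfs\cdot\sfl=\sfs\cdot\sfm=1,\\
\bar\sfs\cdot\sfl=\bar\sfs\cdot\sfm=\bar\sfs\cdot\sfs=0,\qquad \sfs^2=-2.
\end{gathered}
\end{equation}
Only the last equality requires a comment. The divisor of $u/w$, a rational section of $\cO(2)$, is the sum of $\sfs-\bar\sfs$ and the four fiber components $\{u=0\}$. Intersecting with $\sfs$ yields $2=\sfs^2+4$.

We say that $S$ is \emph{of type $\fS_3$} if the splitting field $M$ of $P$ has Galois group $\fS_3$ over $K$, and $L$ is its quadratic subfield. In this case, we let $\tau\in \Gal(M/K)$ be the transposition fixing $\theta$, and $\rho$ a generator of $\Gal(M/L)$. Our examples come from the polynomials
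$$
P_f(x):=x^3-f\cdot(x+1),\qquad f\in K,
$$
of discriminant $f^2(4f-27)$.

\begin{lemm}
\label{lemm:cubic}
Suppose that $f(4f-27)\ne 0$.
\begin{enumerate}
\item The splitting field of $P_f$ contains the roots of $T^2+T+7-f$. In particular, if these generate $L$ and $P=P_f$ is irreducible, then $S$ is of type $\fS_3$.
\item Let $\nu$ be a normalized discrete valuation of a field $F\supseteq K$, with $\nu(f)\in\{1,2\}$. Then $P_f$ is irreducible over $F$, and $\nu$ is totally ramified in $F(\theta)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\theta_1,\theta_2,\theta_3$ be the roots, put $R=\theta_1^2\theta_2+\theta_2^2\theta_3+\theta_3^2\theta_1$, and let $R'$ be obtained by exchanging $\theta_2$ and $\theta_3$. Then
$$
R+R'=-3f,\qquad RR'=9f^2-f^3,
$$
so that $1+R/f$ is a root of $T^2+T+7-f$. This proves (1). For (2), extend $\nu$ to $F(\theta)$. The equation $\theta^3=f\cdot(\theta+1)$ forces $\nu(\theta)>0$, and then $3\nu(\theta)=\nu(f)$.
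\end{proof}

\section{Stable rationality}
\label{sect:stable}

In characteristic $\ne 2$, the following is the theorem of \cite{BCTSS}, as sharpened in \cite{SB}. We keep their strategy of passing to a torsor which is an intersection of two quadrics.

\begin{prop}
\label{prop:stable}
Let $K$ be any field and $S$ a Ch\^atelet surface of type $\fS_3$ over $K$. Then $S\times\bA^2$ is rational.
\end{prop}

\begin{proof}
We regard $L$ and $M$ as affine spaces over $K$, and consider the tori
$$
U_1=\{\lambda\in L\mid \lambda\bar\lambda=1\}\ \subset\ U=\{e\in M\mid e\,\tau(e)=1\},
$$
of dimensions $1$ and $3$. Over the open subset $\{P\ne 0\}\subset\bA^1$, equation \eqref{eqn:chatelet} defines a $U_1$-torsor $S^\circ$, and
$$
z\,\tau(z)=x-\theta,\qquad z\in M,
$$
defines a $U$-torsor $V$. In particular, $V$ is geometrically integral.

First, $V$ is rational. Write $z=c_0+c_1\theta+c_2\theta^2$, with $c_i\in L$, and expand the equation of $V$ in the basis $1,\theta,\theta^2$. The coefficient of $1$ determines $x$. The other two coefficients give
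$$
\Tr_{L/K}(c_0\bar c_1)=-1+Q_1(c_1,c_2),\qquad \Tr_{L/K}(c_0\bar c_2)=Q_2(c_1,c_2),
$$
for some quadratic forms $Q_1,Q_2$ over $K$. The trace form is nondegenerate, so these linear equations determine $c_0$ uniquely wherever $c_1,c_2$ are linearly independent. The resulting rational function $x(c_1,c_2)$ is not a root of $P$, since $P$ has no root in $K$. Thus $(c_1,c_2)$ identifies a nonempty open subset of $V$ with an open subset of $\bA^4$.

Next, $\tau(\rho\theta)=\rho^2\theta$, so that there is a morphism
$$
S^\circ\times U\to V,\qquad ((x,\eta),e)\mapsto \Bigl(x,\frac{e\eta}{x-\rho\theta}\Bigr).
$$
It induces a morphism of $U$-torsors, hence an isomorphism,
$$
(S^\circ\times U)/U_1\cong V,
$$
where $\lambda\in U_1$ acts by $(\eta,e)\mapsto(\lambda^{-1}\eta,\lambda e)$. Define a rational map
$$
\kappa\colon U\dashrightarrow U_1,\qquad \kappa(e)=\Nm_{M/L}(e)\cdot\frac{\overline{\Tr_{M/L}(e)}}{\Tr_{M/L}(e)}.
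$$
The trace is generically invertible: over $\bar K$ the torus $U$ has coordinates $e_1,e_2,e_3$ in which the two components of the trace are $\sum e_i$ and $\sum e_i^{-1}$. For $\lambda\in U_1$ we have
$$
\kappa(\lambda e)=\lambda^3\lambda^{-2}\kappa(e)=\lambda\kappa(e).
$$
So $\kappa$ trivializes the torsor $U\to U/U_1$ over a dense open subset, and
$$
((x,\eta),e)\mapsto ((x,\kappa(e)\eta),eU_1)
$$
induces a birational map from $V$ to $S^\circ\times (U/U_1)$. We conclude by Voskresenskii's theorem that every $2$-dimensional torus is rational \cite[Section 4.9]{Vos}.
\end{proof}

\section{Abel--Jacobi relations}
\label{sect:relations}

Let $k$ be a perfect field, $K=k(t)$, and $S$ a smooth projective geometrically integral surface over $K$. By a \emph{cover} we mean a smooth projective connected curve $Y$ over $\bar k$, with a finite separable morphism to $\bP^1_t$. Given covers $Y$ and $Y'$, every component $Z$ of the normalization of $Y\times_{\bP^1}Y'$ has projections
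$$
p_Z\colon Z\to Y,\qquad q_Z\colon Z\to Y'.
$$
For divisors $\gamma$ on $S_{\bar k(Y)}$ and $\delta$ on $S_{\bar k(Y')}$, we let $(\gamma\cdot\delta)_Z$ be the intersection number of their pullbacks to $S_{\bar k(Z)}$.

Relations of the following kind underlie Kanev's description \cite{Kanev} of intermediate Jacobians of complex del Pezzo fibrations. We need a version with no hypotheses on the characteristic or on the fibers.

\begin{prop}
\label{prop:gram}
Suppose that the function field of $S$ is purely transcendental over $k$. Then there exist a smooth projective curve $D$ over $k$, possibly disconnected or empty, and homomorphisms
$$
a_\gamma\colon \JJ(Y)\to \JJ(D_{\bar k}),
$$
for all covers $Y$ and divisors $\gamma$ on $S_{\bar k(Y)}$, additive in $\gamma$, such that
\begin{equation}
\label{eqn:gram}
a_\delta^\dagger a_\gamma=-\sum_Z(\gamma\cdot\delta)_Z\; q_{Z*}\,p_Z^*.
\end{equation}
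If the cover $Y$ is defined over $k$, then $\sigma(a_\gamma)=a_{\sigma(\gamma)}$ for $\sigma\in \Gal(\bar k/k)$.
\end{prop}

\begin{proof}
Choose a projective threefold $X\to\bP^1$ with generic fiber $S$, and a birational map $\bP^3\dashrightarrow X$. By Abhyankar's resolution of indeterminacies for threefolds over perfect fields (see \cite{Abh} and \cite[Section 2.4]{BW}), there is a composition $W\to\bP^3$ of blow-ups with smooth centers such that $W\to X$ is a morphism. We do not assume that the generic fiber of $W\to \bP^1$ is smooth.

Let $D$ be the disjoint union of the one-dimensional centers. The exceptional divisors define a correspondence $\Phi\in\CH^2(D\times W)$. We pass to $\bar k$ and fix a prime $\ell$, invertible in $k$. By the blow-up formula,
$$
\Phi_*\colon \rH^1(D,\bQ_\ell(1))\to \rH^3(W,\bQ_\ell(2))
$$
is an isomorphism, and $\Phi^t_*\Phi_*=-1$.

Pull $\gamma$ back to the generic fiber of $Y\times_{\bP^1}W\to Y$ and take the closure. This is a cycle $\Gamma_\gamma$ of codimension $2$ on $Y\times W$, supported on $Y\times_{\bP^1}W$. We let $a_\gamma$ be the homomorphism induced by
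$$
-\Phi^t\circ\Gamma_\gamma\in\CH^1(Y\times D).
$$
It is additive in $\gamma$, and compatible with the Galois action because $W$ and $\Phi$ are defined over $k$. Identifying $\rH^1$ of a curve with the rational Tate module of its Jacobian, we have $\Gamma_{\gamma*}=\Phi_*a_\gamma$. By Poincar\'e duality, $\Gamma^t_{\delta*}=a_\delta^\dagger\Phi_*^t$ on $\rH^3$. Therefore the correspondence $\Gamma_\delta^t\circ\Gamma_\gamma$ induces $-a_\delta^\dagger a_\gamma$.

This correspondence is the pushforward to $Y\times Y'$ of the refined intersection product
$$
(\Gamma_\gamma\times Y')\cdot(Y\times\Gamma_\delta^t)
$$
on $Y\times W\times Y'$. Thus it is represented by a $1$-cycle $\sum_Z n_Z[Z]$ on the curve $Y\times_{\bP^1}Y'$. Every component of this curve dominates $\bP^1$, so we may compute $n_Z$ over a dense open $T\subset\bP^1$ over which $Y$ and $Y'$ are \'etale. Over $T$, the divisors
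$$
(Y\times_T W)\times Y'\qquad\text{and}\qquad Y\times(W\times_T Y')
$$
are smooth and meet transversally along $Y\times_TW\times_TY'$. The product is therefore the intersection, on this smooth threefold, of the Cartier divisors obtained by pulling back $\Gamma_\gamma$ and $\Gamma^t_\delta$. Its degree over the generic point of $Z$ is $(\gamma\cdot\delta)_Z$, by the projection formula for the birational morphism $W_{\bar k(Z)}\to S_{\bar k(Z)}$. So $n_Z=(\gamma\cdot\delta)_Z$, which proves \eqref{eqn:gram}.
\end{proof}

\section{Obstructions}
\label{sect:obstr}

In the first two subsections, $S$ is a Ch\^atelet surface over $K=k(t)$, and $X$ is a threefold over $k$ with the same function field.

\subsection*{Algebraically closed fields}
Let $k=\bar k$ and let $S$ be of type $\fS_3$. The fields $M\supset L\supset K$ correspond to covers
$$
Y\stackrel{\pi}{\longrightarrow}B\longrightarrow\bP^1,
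$$
where $\pi$ is the quotient by $\langle\rho\rangle$.

\begin{theo}
\label{thm:irr}
Suppose that $B$ has genus $g\ge 1$ and that $\pi$ is ramified at more than $18g+6$ points. Then $X$ is not rational.
\end{theo}

\begin{proof}
Suppose that $X$ is rational. Proposition~\ref{prop:gram} provides $A=\JJ(D)$ and homomorphisms
$$
a_\sfs,\ a_\sfm\colon\JJ(B)\to A,\qquad a_\sfl\colon\JJ(Y)\to A.
$$
The components of $B\times_{\bP^1}B$ are the diagonal and the graph of the covering involution $\iota$, which acts on $\JJ(B)$ as $-1$. By \eqref{eqn:gram} and \eqref{eqn:numbers},
\begin{equation}
\label{eqn:A2}
a_\sfs^\dagger a_\sfs=a_\sfm^\dagger a_\sfm=2,\qquad a_\sfs^\dagger a_\sfm=a_\sfm^\dagger a_\sfs=-1.
\end{equation}
The components of $Y\times_{\bP^1}B$ are the graphs of $\pi$ and $\iota\pi$, and those of $Y\times_{\bP^1}Y$ are the graphs of the elements of $\fS_3$. We have $\tau(\sfl)=\bar\sfl$, and the four elements other than $1,\tau$ move $\sfl$ to different fibers of the conic bundle. Hence
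\begin{equation}
\label{eqn:line}
a_\sfs^\dagger a_\sfl=-\pi_*,\qquad a_\sfl^\dagger a_\sfl=1-\tau_*.
\end{equation}
Since $\pi_*\ne 0$, there is a factor $A_0=\JJ(D_0)$ of $A$, with projection $\pr\colon A\to A_0$, such that
$$
\pr\circ a_\sfs\ne 0\qquad\text{and}\qquad a:=\pr\circ a_\sfl\ne 0.
$$
By \eqref{eqn:line}, $\|a\|^2\le 2$. Put $e=\dim(A_0)$.

\medskip
\noindent{\bf Step 1}: \emph{We have $e\le 3g+1$.}

By \eqref{eqn:A2}, the endomorphisms
$$
r_\sfs=1-a_\sfs a_\sfs^\dagger,\qquad r_\sfm=1-a_\sfm a_\sfm^\dagger
$$
are self-adjoint involutions of $A$, so they preserve the polarization. They act on $\bZ a_\sfs\oplus\bZ a_\sfm$ as the simple reflections of the root lattice $\mathsf A_2$. They act trivially on the orthogonal complement of $A':=\mathrm{im}(a_\sfs)+\mathrm{im}(a_\sfm)$. Thus $\omega=r_\sfs r_\sfm$ satisfies
$$
\omega^3=1,\qquad (1+\omega+\omega^2)a_\sfs=0,\qquad \dim\,\mathrm{im}(1-\omega)\le\dim(A')\le 2g.
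$$

The automorphism $\omega$ permutes the factors of $A$. If it moves $A_0$, then on the product of the three factors in the orbit of $A_0$ the image of $1-\omega$ has dimension $2e$, and $e\le g$. Otherwise, $\omega$ commutes with $\pr$. It acts nontrivially on $A_0$, since a trivial action would give
$$
3\,\pr\circ a_\sfs=\pr\circ(1+\omega+\omega^2)a_\sfs=0.
$$
We may assume that $e\ge 2$. As $\omega=\omega^4$, the Torelli theorem shows that $\omega|_{A_0}$ is induced by an automorphism of $D_0$ of order $3$. The genus $e'$ of the quotient curve is the dimension of the fixed locus of $\omega$ in $A_0$, so $e'\ge e-2g$. The Hurwitz inequality, valid also in the wild case, yields
$$
e-1\ge 3(e'-1)\ge 3(e-2g-1),
$$
that is, $e\le 3g+1$.

\medskip
\noindent{\bf Step 2}: \emph{We have $a=b\,\pi_*$, for a homomorphism $b\colon\JJ(B)\to A_0$.}

Consider the morphism
$$
\psi\colon Y\to A_0,\qquad y\mapsto a([y]-[\rho y]).
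$$
Up to translation, it is the composite of an Abel--Jacobi map with $u=a(1-\rho_*)$. The eigenvalues of
$$
(1-\rho_*)^\dagger(1-\rho_*)=2-\rho_*-\rho_*^{-1}
$$
lie in $\{0,3\}$, so $\|u\|^2\le 6$. By \eqref{eqn:degree} and Step 1,
$$
\deg\psi^*\Theta\le 6e\le 18g+6.
$$
Suppose that $\psi$ takes a value $\xi\ne 0$. Since the polarization is principal, $\Theta$ is not invariant under translation by $\xi$. So some translate of $\Theta$ contains $0$ and does not contain $\xi$. Its pullback is an effective divisor on $Y$ containing all fixed points of $\rho$. There are more than $18g+6$ of these, a contradiction. Thus $\psi=0$. The morphism $y\mapsto a([y]-[y_0])$, for a base point $y_0$, is then $\rho$-invariant. It factors through $B$, and this gives $b$.

\medskip
\noindent{\bf Step 3}: \emph{Conclusion.}

We have $b\ne 0$, and $a\pi^*=b\,\pi_*\pi^*=3b$. Also, $\|\pi^*\|^2=\|\pi_*\pi^*\|=3$. With \eqref{eqn:one}, we arrive at the contradiction
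$$
9\le\|3b\|^2\le\|a\|^2\,\|\pi^*\|^2\le 6. \qedhere
$$
\end{proof}

The use of automorphisms and the Torelli theorem to restrict products of Jacobians, as in Step 1, appears in \cite{Beauville}. There the automorphisms come from the threefold, whereas $\omega$ is built from the relations \eqref{eqn:A2}.

\subsection*{Nonclosed fields}
The next statement is the twisting argument of \cite[Section 3]{BW}, applied to Ch\^atelet fibrations.

\begin{prop}
\label{prop:twist}
Let $k'/k$ be a separable quadratic extension and $L=k'(t)$. Suppose that $P$ is irreducible over $\bar k(t)$, and that the curve $C$ with function field $\bar k(t)(\theta)$ has genus $\ge 3$. Then $X$ is rational over $k'$, but not over $k$.
\end{prop}

\begin{proof}
Over $k'$ we have the equation $uv=P$, which is linear in $v$. For the second assertion we may replace $k$ by its perfect closure; then the cover $C$ is defined over $k$. Suppose that $X$ is rational, and consider
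$$
a_\sfl,\ a_{\bar\sfl}\colon\JJ(C)\to\JJ(D_{\bar k}).
$$
In \eqref{eqn:gram}, only the diagonal of $C\times_{\bP^1}C$ contributes, as the other components correspond to pairs of distinct fibers. We get
$$
a_\sfl^\dagger a_\sfl=1,\qquad (a_\sfl+a_{\bar\sfl})^\dagger(a_\sfl+a_{\bar\sfl})=0.
$$
So $a_\sfl$ is a polarized isomorphism onto a factor $\JJ(D_0)$, and $a_{\bar\sfl}=-a_\sfl$. Every $\sigma\in\Gal(\bar k/k)$ sends $a_\sfl$ to $\pm a_\sfl$, hence preserves the component $D_0$. Write $a_\sfl=\pm\phi_*$, for an isomorphism $\phi\colon C\to D_0$ over $\bar k$. If $\sigma$ is nontrivial on $k'$, then $\sigma(a_\sfl)=-a_\sfl$, and the automorphism $\phi^{-1}\circ\sigma(\phi)$ of $C$ acts on $\JJ(C)$ as $-1$. But $C$ is trigonal of genus $\ge 3$, hence non-hyperelliptic.
\end{proof}

\subsection*{Cremona transformations}
Now let $k=\bC$, and let $C$ be a non-hyperelliptic curve of genus $\ge 3$. We promote the sign in the Torelli theorem to a character of $\Cr_3$. The first nontrivial characters of this group were obtained in \cite{BLZ}, from the Sarkisov program. The comparison of exceptional divisors with factors of intermediate Jacobians, which we refine here, is used in \cite{LS} to prove the vanishing of motivic invariants of birational self-maps of complex threefolds.

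For a principally polarized abelian variety $A_0\cong\JJ(C)$, the set of polarized isomorphisms $\JJ(C)\to A_0$, modulo $\Aut(C)$, is a torsor under $\{\pm1\}$. For any principally polarized $A$, let $\Or_C(A)$ be the tensor product of these torsors over all factors $A_0\cong\JJ(C)$ of $A$; the empty product is $\{\pm1\}$. A polarized automorphism of $A$ acts on $\Or_C(A)$ by a sign.

Let $p\colon W\to V$ be a birational morphism of smooth projective rational threefolds. By \cite[Section 3]{CG}, there is a polarized decomposition of the intermediate Jacobian
$$
\IJ(W)=p^*\IJ(V)\times A(p),\qquad A(p)=\ker(p_*).
$$
We introduce
\begin{itemize}
\item $\cF(p)$, the set of factors of $A(p)$, and
\item $\cE(p)$, the set of $p$-exceptional prime divisors $E$ that are birational to $C_E\times\bP^1$, for a curve $C_E$ of positive genus.
\end{itemize}
For $E\in\cE(p)$, with resolution $\widetilde E$, the Gysin map $\rH^1(\widetilde E)\to\rH^3(W)$ defines a homomorphism
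$$
\gamma_E\colon\JJ(C_E)=\Pic^0(\widetilde E)\to\IJ(W).
$$
Its image lies in $A(p)$, because $p(E)$ has dimension $\le 1$ and thus has no homology in degree $3$. If $q\colon W'\to W$ is another such morphism, then we have identifications
$$
\cE(pq)=\cE(p)\sqcup\cE(q),\qquad\cF(pq)=\cF(p)\sqcup\cF(q),
$$
and $q_*\gamma_{E'}=\gamma_E$ for the proper transform $E'$ of $E\in\cE(p)$. A \emph{matching} for $p$ is a bijection $\mu\colon\cE(p)\to\cF(p)$ such that, for all $E$, the component of $\gamma_E$ in $\mu(E)$ is nonzero. The union of matchings for $p$ and for $q$ is a matching for $pq$.

\begin{lemm}
\label{lemm:matching}
There is a unique matching $\mu$ for $p$. The components $\JJ(C_E)\to\mu(E)$ of the maps $\gamma_E$ are polarized isomorphisms.
\end{lemm}

\begin{proof}
Suppose first that $p$ is a composition of blow-ups with smooth connected centers. List $\cE(p)=\{E_i\}$ and $\cF(p)=\{A_i\}$ in the order of their creation. The component of $\gamma_{E_i}$ in $A_j$ is zero for $j<i$ and is a polarized isomorphism for $j=i$. So $E_i\mapsto A_i$ is the only matching.

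Next, we always have $|\cE(p)|=|\cF(p)|$. Indeed, attach to a birational map the number of irrational ruled divisors it extracts, minus the number it contracts. This is additive under composition, and for a blow-up with smooth center it equals the change in the number of factors of the intermediate Jacobian. By weak factorization \cite{AKMW}, the same holds for every birational map.

In general, choose $q\colon W'\to W$ such that $pq$ is a composition of blow-ups with smooth centers. The matching for $pq$ sends $\cE(q)$ into $\cF(q)$, since $\gamma_E$ has image in $A(q)$ for $E\in\cE(q)$. By the count, it sends $\cE(q)$ onto $\cF(q)$. Thus it restricts to matchings for $q$ and for $p$, whose components are polarized isomorphisms. Any matching for $p$, together with this matching for $q$, gives the unique matching for $pq$. This proves uniqueness.
\end{proof}

\begin{prop}
\label{prop:sign}
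There is a homomorphism
$$
\varepsilon_C\colon\Cr_3\to\{\pm1\}
$$
with the following property: if $\varphi\in\Cr_3$ is birationally conjugate to a regular automorphism of a smooth projective threefold $V$, then $\varepsilon_C(\varphi)$ is the sign by which this automorphism acts on $\Or_C(\IJ(V))$. In particular, $\varepsilon_C$ is trivial on all conjugates of $\PGL_4(\bC)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemm:matching} and the Torelli theorem, $\mu(E)\cong\JJ(C)$ if and only if $C_E\cong C$. The isomorphisms $\JJ(C_E)\to\mu(E)$ therefore determine an element $o(p)\in\Or_C(A(p))$, and we obtain an isomorphism of torsors
$$
p^\sharp\colon\Or_C(\IJ(V))\to\Or_C(\IJ(W)),\qquad o\mapsto p^*o\otimes o(p).
$$
Uniqueness of matchings gives $(pq)^\sharp=q^\sharp p^\sharp$. For a birational map $\varphi\colon V\dashrightarrow V'$, choose $p\colon W\to V$ such that $\varphi p$ is a morphism, and put
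$$
\varphi^\sharp=(p^\sharp)^{-1}(\varphi p)^\sharp.
$$
Any finite set of models is dominated by a single one, so $\varphi^\sharp$ is independent of $p$ and compatible with composition. When $V=V'$, it is multiplication by a sign, which is unchanged under birational conjugation. This is $\varepsilon_C(\varphi)$. For regular $\varphi$ we may take $p$ to be the identity. The last assertion follows from $\IJ(\bP^3)=0$.
\end{proof}

\section{Applications}
\label{sect:appl}

\subsection*{Arbitrary fields}
Put
$$
c=t^5+t,\qquad h=t^{50},\qquad f=7+h+h^2+c\,(1+2h)^2\in\bZ[t].
$$

\begin{theo}
\label{thm:main}
Let $k$ be any field, and let $X\subset\bA^4$ be given by
$$
y^2+yz-c(t)z^2=x^3-f(t)(x+1).
$$
Then $X\times\bA^2$ is rational over $k$, and $X$ is not rational over $\bar k$.
\end{theo}

\begin{proof}
Let $K=k(t)$ and $L=K(\beta)$, where $\beta^2+\beta=c$. Since $c$ has odd degree, $L/K$ is a separable quadratic extension, and remains so over $\bar k$. The equation of $X$ reads
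$$
\Nm_{L/K}(y-\beta z)=P_f(x).
$$
The polynomial $f$ is nonconstant in every characteristic, so $f(4f-27)\ne 0$. The element $\alpha=h+(1+2h)\beta$ generates $L$ and satisfies
\begin{equation}
\label{eqn:alpha}
\alpha^2+\alpha+7-f=0.
\end{equation}
We also record the identity
\begin{equation}
\label{eqn:4f}
4f=27+(1+4c)(1+2h)^2.
\end{equation}

Let $B\to\bP^1$ be the double cover over $\bar k$ defined by $L$. We claim that $g(B)\in\{1,2\}$. In characteristic $2$ it is an Artin--Schreier curve of genus $2$, \'etale over $\bA^1$. Otherwise, $B$ is obtained by adjoining a square root of $1+4c=4t^5+4t+1$. A multiple root of this polynomial satisfies $5t^4+1=0$, hence $16t+5=0$, and can occur only in characteristic $\ne 5$. The second derivative $80t^3$ does not vanish there. So $1+4c$ has five simple roots, or three simple roots and a double root. This proves the claim.

Next, we claim that $f$ has at least $24$ zeros of order $1$ or $2$ in $\bar k$, over which $B$ is unramified.

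\medskip
\noindent{\bf Characteristic $2$}: Here $f=t^{100}+t^{50}+t^5+t+1$ and $f'=(t+1)^4$. As $f(1)=1$, there are $100$ simple zeros.

\medskip
\noindent{\bf Characteristic $3$}: By \eqref{eqn:4f}, $f=(1+4c)(1-t^{50})^2$. At least $45$ of the $50$ distinct roots of $1-t^{50}$ are not roots of $1+4c$, and these are as required.

\medskip
\noindent{\bf Other characteristics}: We have $\deg(f)=105$. By \eqref{eqn:4f}, neither $1+4c$ nor $1+2h$ vanishes at a zero of $f$. Moreover,
$$
f'=(1+2h)Q,\qquad Q=c'(1+2h)+h'(1+4c),
$$
where $\deg(Q)\le 54$ and $Q(0)=1$. Hence the orders $e_i$ of the zeros of $f$ satisfy $\sum(e_i-1)\le 54$. So there are at least $51$ distinct zeros, of which at most $27$ have order $\ge 3$.

\medskip
By Lemma~\ref{lemm:cubic}(2), $P_f$ is irreducible over $\bar k(B)$. By \eqref{eqn:alpha} and Lemma~\ref{lemm:cubic}(1), the generic fiber of $X$ over the $t$-line is of type $\fS_3$, over $k(t)$ as well as over $\bar k(t)$. Proposition~\ref{prop:stable} shows that the function field of $X\times\bA^2$ is purely transcendental over $k(t)$, hence over $k$.

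Again by Lemma~\ref{lemm:cubic}(2), the cover $\pi\colon Y\to B$ is ramified over both points of $B$ above each of the $24$ zeros. Since
$$
48>42\ge 18\,g(B)+6,
$$
Theorem~\ref{thm:irr} shows that $X$ is not rational over $\bar k$.
\end{proof}

\subsection*{Geometrically rational threefolds}
The following applies, in particular, to all finite fields. For $k$-unirational threefolds in place of stably rational ones, it is due to \cite[Theorems 1.1 and 1.2]{BW}.

\begin{theo}
\label{thm:finite}
Let $k'/k$ be a separable quadratic extension. There is a threefold $X$ over $k$ such that $X\times\bA^2$ is rational over $k$, and $X$ is rational over $k'$ but not over $k$.
\end{theo}

\begin{proof}
Choose $\beta\in k'\setminus k$ of trace $-1$, and a nonzero $\beta_0\in k'$ of trace $0$. The polynomial
$$
F(T)=7-\Nm_{k'/k}(\beta+\beta_0T)\in k[T]
$$
has degree $2$. Let $\lambda\in\bar k$ be a root. Choose $b\in\{0,1\}$ with $b\ne\lambda$, and an integer $d\ge 5$ invertible in $k$. Put
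$$
h=t^d+b,\qquad f=F(h),\qquad L=k'(t).
$$
Then $\beta+\beta_0h$ generates $L$ over $K=k(t)$, and is a root of $T^2+T+7-f$. The $d$ distinct roots of $h-\lambda$ are zeros of $f$ of order $1$ or $2$. By Lemma~\ref{lemm:cubic}, $P_f$ is irreducible over $\bar k(t)$, the surface $\Nm_{L/K}(\eta)=P_f(x)$ is of type $\fS_3$, and the triple cover $C\to\bP^1$ defined by $P_f$ is totally ramified over at least $d$ points. By the Hurwitz inequality, $g(C)\ge d-2\ge 3$. We apply Propositions~\ref{prop:stable} and~\ref{prop:twist}.
\end{proof}

\begin{exam}
Let $k=\bF_q$, with $q\equiv 2\pmod 3$, and let $k'$ be obtained by adjoining a primitive cube root of unity. Then we may take
$$
y^2+yz+z^2=x^3+t^4+t.
$$
Indeed, the left side is the norm form of $k'/k$. The right side defines a smooth plane quartic, and its splitting field over $k(t)$ has group $\fS_3$ and contains $k'$.
\end{exam}

\subsection*{Cyclic actions}
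Let $k=\bC$, let $n\ge 2$ be even, and let $\zeta$ be a primitive $n$-th root of unity. Consider a polynomial
$$
q(t)=t^{n/2}h(t^n),\qquad h\in\bC[T],
$$
of degree $d\ge 3$, such that $f=(q^2+27)/4$ has simple zeros. The last condition says that $\pm\sqrt{-27}$ are not critical values of $q$, and holds for general $h$. We define $\varphi_q\in\Cr_3$ by
$$
\varphi_q\colon(u,x,t)\mapsto\Bigl(\frac{x^3-f(t)(x+1)}{u},\ x,\ \zeta t\Bigr).
$$
Since $f(\zeta t)=f(t)$, it has order $n$.

Let $C_q$ be the smooth projective model of the curve $\{P_f=0\}$, which is irreducible by Lemma~\ref{lemm:cubic}(2). The discriminant $f^2q^2$ of $P_f$ is a square, so $C_q\to\bP^1_t$ is a cyclic triple cover. It is obtained by base change from the map $x\mapsto x^3/(x+1)$, whose only point of total ramification lies over $0$. Hence it is branched exactly at the $2d$ zeros of $f$. Thus $C_q$ has genus $2d-2\ge 4$ and is non-hyperelliptic.

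\begin{theo}
\label{thm:cremona}
The transformations $\varphi_q$ have the following properties:
\begin{enumerate}
\item $\varphi_q\times\mathrm{id}_{\bA^2}$ is conjugate in $\Cr_5$ to $\mathrm{diag}(\zeta,1,1,1,1)$;
\item $\varphi_q$ is not a product of linearizable elements of $\Cr_3$;
\item if $\varphi_q$ and $\varphi_{q'}$ are conjugate in $\Cr_3$, then $C_q\cong C_{q'}$.
\end{enumerate}
For every even $n$, they represent uncountably many conjugacy classes.
\end{theo}

\begin{proof}
Put $K=\bC(t^n)$ and $L=K(q)=\bC(t^{n/2})$. The polynomial $T^2+T+7-f$ has discriminant $q^2$, so by Lemma~\ref{lemm:cubic} the Ch\^atelet surface $S$ over $K$ associated with $L$ and $P_f$ is of type $\fS_3$. We have
$$
\bC(t)\otimes_KK(S)=\bC(u,x,t),\qquad uv=P_f.
$$
The generator $t\mapsto\zeta t$ of $\Gal(\bC(t)/K)$ is nontrivial on $L$. So it exchanges $u$ and $v$, and acts on this field as $\varphi_q$. By Proposition~\ref{prop:stable}, adjoining two variables to $K(S)$ gives a purely transcendental extension $K(z_1,\ldots,z_4)$. In the coordinates $t,z_1,\ldots,z_4$ we obtain (1).

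For (2) and (3) we construct a regular model. The group $G=\langle\varphi_q\rangle$ acts on $\bP^1_x\times\bP^1_t$ and fixes the rational function $P_f$. The divisor of this function consists of a birational image of $C_q$, with multiplicity $1$, and rational curves. We make it a simple normal crossing divisor by equivariant blow-ups, and then blow up the points where two components of odd multiplicity meet. On the resulting rational surface $\Sigma$,
$$
\mathrm{div}(P_f)=\Delta-2H,
$$
where $H$ is a $G$-invariant divisor and $\Delta$ is the disjoint union of $C_q$ and smooth rational curves. Let $\delta$ be $P_f$, viewed as a section of $\cO(2H)$ with divisor $\Delta$, and let $W\to\Sigma$ be the conic bundle
$$
uv=\delta w^2,
$$
where $u,v$ take values in $\cO(H)$ and $w$ in $\cO$. This is a smooth projective threefold on which $\varphi_q$ acts regularly, exchanging $u$ and $v$.

The morphism given by $(u:w)=(\delta w:v)$ presents $W$ as the blow-up of a $\bP^1$-bundle over $\Sigma$ along a copy of $\Delta$. Consequently, the Abel--Jacobi map for the lines $\sfl_y=\{u=0\}$ over the points $y\in C_q$ is a polarized isomorphism
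$$
\JJ(C_q)\cong\IJ(W).
$$
We determine the action as in \cite[Example 6.3]{KTT}. Let $\phi$ be the automorphism of $C_q$ induced by $t\mapsto\zeta t$. Then $\varphi_q(\sfl_y)=\bar\sfl_{\phi(y)}$. The cycles $\sfl_y+\bar\sfl_y$ are fibers over points of a rational surface, hence are rationally equivalent to each other. So $\varphi_q$ acts on $\JJ(C_q)$ as $-\phi_*$. By Proposition~\ref{prop:sign},
$$
\varepsilon_C(\varphi_q)=
\begin{cases}
-1, & \text{if $C\cong C_q$},\\
1, & \text{otherwise}.
\end{cases}
$$
This proves (2) and (3).

Finally, for $d\ge 4$ the curve $C_q$ has a unique trigonal pencil, so it determines the set of zeros of $q^2+27$ up to $\PGL_2(\bC)$. This set determines $q$ up to sign, because $q(0)=0$. Thus the polynomials $h$ that lead to a given curve form a set of dimension at most $3$. As soon as $\deg(h)\ge 3$, we obtain uncountably many conjugacy classes.
\end{proof}

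\begin{exam}
Take $n=2$ and $q=t^3$, and rescale $u$. The birational involution
$$
(u,x,t)\mapsto\Bigl(\frac{4x^3-(t^6+27)(x+1)}{u},\ x,\ -t\Bigr)
$$
of $\bP^3$ is stably linearizable. It is not linearizable, as is detected by the character $\varepsilon_C$ of a curve of genus $4$.
\end{exam}

\end{document}
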